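\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\M}{\mathfrak M}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fw}{\mathfrak w}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\den}{den}

\begin{document}
\title{A sharp Roth-type theorem in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_1,\dots,c_s$ be non-zero integers with sum zero. We bound the size of a subset of $[X]$ with no non-trivial solution to $c_1x_1^2+\dots+c_sx_s^2=0$. If $s=4$ and $c_1c_2c_3c_4$ is not a square, the largest such set has order of magnitude exactly $X/\log X$. In every other case with $s\ge4$, its size is $O(X\exp(-(\log X)^c))$.
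\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Roth \cite{Roth} showed that dense sets of integers contain non-trivial solutions of
\begin{equation}\label{lin}
c_1y_1+\dots+c_sy_s=0
\end{equation}
when the $c_i$ are non-zero integers with sum zero. Bounds of the shape of Behrend's example are now known, by Schoen and Sisask \cite{SS} for $s\ge4$ and Kelley and Meka \cite{KM} for $s=3$. Our subject is the equation
\begin{equation}\label{quad}
c_1x_1^2+\dots+c_sx_s^2=0 .
\end{equation}
Following Browning and Prendiville \cite{BP}, fix a non-empty finite union $K$ of proper subspaces of the hyperplane \eqref{lin}, each containing the diagonal. A solution of \eqref{quad} is \emph{$K$-trivial} if $(x_1^2,\dots,x_s^2)\in K$. Call a set \emph{free} if it contains only $K$-trivial solutions, and let $r(X)$ be the size of the largest free subset of $[X]$. The main theorem of \cite{BP} is that $r(X)\ll X(\log\log\log X)^{1-s/2+\varepsilon}$ for $s\ge5$.

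\begin{theorem}\label{main}
Let $s\ge4$, and let $c_1,\dots,c_s$ be non-zero integers with sum zero.
\begin{enumerate}
\item[(i)] If $s=4$ and $c_1c_2c_3c_4$ is not a square, then $r(X)\asymp X/\log X$.
\item[(ii)] Otherwise $r(X)\ll X\exp(-(\log X)^c)$ for some $c>0$.
\end{enumerate}
The constants depend only on the $c_i$ and the number of subspaces in $K$.
\end{theorem}

Part (i) applies to $x^2+y^2+z^2=3w^2$, for instance. Its lower bound comes from primes in a suitable residue class, so the analogue of (ii) is false for these equations. The colouring problem does not see this obstruction.

\begin{corollary}\label{rado}
For $s\ge4$ there is $C$ such that every $r$-colouring of the primes up to $\exp(C(\log 2r)^C)$ contains a monochromatic solution of \eqref{quad} with the $x_i$ distinct.
\end{corollary}

The range $s\ge4$ cannot be extended, since there is a set of positive density with no non-constant solution of $x^2+y^2=2z^2$ \cite{Means}. We do not determine the best exponent in (ii). It is at most $1/2$ when only one coefficient is negative, as one sees by translating Behrend's set.

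Before \cite{BP}, the equation was studied by Smith, Keil and Henriot. The strongest of their results \cite{Hen} gives $X(\log X)^{-c}$, for $s\ge7$ and at least two coefficients of each sign. An alternative to the transference method of \cite{BP} is developed in \cite{CPV}. In four variables, Szemer\'edi's theorem applies if the quadric contains a suitable rational line, as explained in \cite{BP}, and Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY} obtain a strong bound for $x^2+y^2=z^2+w^2$.

We borrow several ideas. The obstruction in (i) is the failure of strong approximation on the cone \eqref{quad}, found by Lindqvist \cite{Lin} and explained by Bright and Kok \cite{BK}. Moduli with many split prime factors are exploited in \cite{CMPSY}. Our use of concatenation and the quasipolynomial inverse theorem follows Green and Sawhney \cite{GS}; see also the recent work \cite{Four} on four squares of primes. Grid counts and sifting come from \cite{KM,KLM}, and the duality in \S\ref{s:res} from Bourgain \cite{Bou}.

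\section{The structure of the argument}\label{s:str}

If $s=4$, put $d_0=c_1c_2c_3c_4$ and let $\chi$ be the Kronecker symbol $(4d_0/\cdot)$. If $s\ge5$, put $\chi=1$. An integer is \emph{$Z$-rough} if its prime factors all exceed $Z$. The upper bounds are deduced in \S\ref{s:end} from the following result.

\begin{proposition}\label{key}
Given $0<\vartheta\le1/4$ there is $c>0$ with the following property. Let $P$ be large, with $P\le\exp((\log X)^c)$, and put $Z=\exp((\log X)^\vartheta)$ and $L=(\log P)^c$. Let $A\subset(X/2,X]$ be free, with $\chi=1$ on $A$. Suppose that either
\begin{enumerate}
\item[(a)] $P=\exp((\log X)^c)$ and every element of $A$ is $Z$-rough; or
\item[(b)] $s=4$ and every element of $A$ is a prime in $(P,2P]$ times a prime.
\end{enumerate}
Then $|A|\le e^{-L}X/\log X$.
\end{proposition}

Suppose that $A$ is a counterexample. In \S\ref{s:W} we find a quadratic Bohr set on which $A$ has no density increment. In \S\ref{s:conf} we show that the solutions in $A$ are counted by the circle method on a sparse set of arcs. The restriction estimate of \S\ref{s:res} shrinks these arcs until their number depends only on $L$. In \S\ref{s:dec} we show that the lack of an increment forces Fourier decay on them. The contradiction is reached in \S\ref{s:key}.

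Put $T=e^L$ and $J=\exp(L^3)$. The parameters
\[
1/\gamma_0,\quad \Xi,\quad \log R_1,\quad \log R,\quad E,\quad w,\quad \log R^+
\]
are powers of $L$ with constant exponents, each sufficiently large in terms of those before it. The constant in Proposition \ref{key} is chosen last. Put $\eta=\gamma_0^2$. We write $a\lesssim b$ if $a\le L^Cb$ with $C$ independent of these exponents. Other occurrences of $c$ and $C$ denote varying positive constants, and $Q^\#$ denotes a quantity of size $\exp((\log Q)^{O(1)})$.

Rationals are taken modulo $1$. We write $\den r$ for the denominator of $r$, $\omega(q)$ for the number of primes dividing $q$, $e_\theta(v)=e(\theta v)$, and $\hat G(\alpha)=\sum_vG(v)e(\alpha v)$.

\section{The majorant and the $W$-trick}\label{s:W}

Let $C_0$ be a multiple of $8c_1\cdots c_s$, given by Lemma \ref{param} if $s=4$. At the cost of a constant factor, $A$ lies in one class $b_0\bmod C_0$.

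Let $\mathfrak s^0$ be the indicator function of the $Z$-rough integers, normalised to have mean $1$. In case (a) put $\mathfrak s=\mathfrak s^0$ and $\cD=\{1\}$. In case (b) let $\cD$ be the set of primes in $(P,2P]$. Let $\mathfrak s$ be the normalised product of $\mathfrak s^0$ with an upper bound sieve of level $X^{1/100}$ for the primes in $(Z,X^{1/1000}]$, so that $\mathfrak s\asymp\log X$ on large primes \cite[Ch.~6]{FI}. The weight
\[
\fw(x)=\E_{d\in\cD}\,d\,1_{d\mid x}\,\mathfrak s(x/d)
\]
satisfies $\sum_{x\in A}\fw(x)\ge T^{-2}X$.

A \emph{modulus} $W$ is divisible by $C_0^2$ and by all primes up to $w$, and satisfies $|W|\le\exp((\log R^+)^3)$. A \emph{centre} is an integer $t\asymp X^2$ congruent modulo $W$ to the square of a unit in the class $b_0$. Let $\nu(v)$ be proportional to $x\fw(x)$ if $v=(x^2-t)/W$ with $0<x\equiv b_0\pmod{C_0}$, and zero otherwise. Normalise $\nu$ to have mean $1$, and define $\nu^0$ likewise using $\mathfrak s^0$. We regard functions of $x$ as functions of $v$.

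Let $N\asymp X^2/|W|$. Fix a bump function $\Phi$, equal to $1$ on $|v|\le cN$ and supported on $|v|\le2cN$, with $\hat\Phi(\beta)\ll N\exp(-c\sqrt{N\|\beta\|})$.

The \emph{local model} is $\prod_{p\le Z,\,p\nmid W}\Z_p$, with the density $\fw_0$ obtained by interpreting roughness as being a unit. Put $S(r)=\int\fw_0\,e(rv)$ if $(\den r,W)=1$, and $S(r)=0$ otherwise. Write $S^*$ for the case $\cD=\{1\}$. It is multiplicative, is supported on squarefree denominators, and satisfies $|S^*(a/p)|\le2p^{-1/2}$. Hence $S=S^*$ on denominators up to $P$, and
\[
S(r)\ll(\log P)\,\varsigma(r),\qquad \varsigma(r):=4^{\omega(\den r)}(\den r)^{-1/2}.
\]
For $R'\le Z$ we have
\begin{equation}\label{weyl}
\widehat{\nu\Phi}(\alpha)=\sum_{\den r\le R'}S(r)\hat\Phi(\alpha-r)+O(NR'^{-1/4}).
\end{equation}
Indeed, the fundamental lemma traps $\mathfrak s^0$ between divisor sums of level $Z^{\log Z}$ whose means differ by $O(Z^{-10})$. Weyl's inequality, applied in each progression, disposes of $\alpha$ outside the major arcs of height $X^{1/3}$. On those arcs the sum factors into local integrals, and a prime greater than $Z$ in the denominator contributes $O(Z^{-1/3})$. The same argument applies to $\nu^0$ and to a positive proportion of $\cD$. It applies to a single $d\in\cD$ with an extra factor $P$ in the error.

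A \emph{norm} of rank $d$ and height $H\ge T^3$ is a function
\[
|v|=H\Big(v^2/N^2+\sum_{j\le d}\sin^2\pi\xi_jv\Big)^{1/2}.
\]
We always have $d,\log H\le\Xi^2$. Its \emph{weight} $\varpi$ is the probability measure on $\Z$ proportional to $e^{-|v|^2}$, and its \emph{bulk} is $\{|v|\le T\}$. Put $\Sigma_Y=\{\xi:\|\xi v\|\le Y|v|\text{ for all }v\}$. The pigeonhole principle and the Fourier series of $\exp(-H^2\sin^2\pi y)$ give the following facts.
\begin{itemize}
\item We have $\hat\varpi\ge0$ and $N\|\varpi\|_\infty=N\|\hat\varpi\|_1\le\exp(\Xi^5)$.
\item The tails of $\varpi$ outside the bulk, and of $\hat\varpi$ outside $\Sigma_T$, are $O(\exp(-T^{1/3}))$. We discard them without comment.
\item On $\Sigma_Y$ we have $\hat\varpi=1+O(TY)$. In the bulk, $\varpi(v+v')=(1+O(T|v'|))\varpi(v)$ for $|v'|\le1/T$.
\end{itemize}

A norm is \emph{pure to level $R$}, or simply \emph{pure}, if $\Sigma_R$ contains no non-zero rational of denominator at most $R$. Any norm can be purified. Let $V$ be the greatest common divisor of $\{v:|v|\le R^{-3}\}$, so $V\le R^{O(d+1)}$ by Dirichlet's theorem. Then $v\mapsto|Vv|$ is pure, with the same rank and height. The same works at level $R^+$. Replacing $|v|$ by $|qv|$ or $q|v|$ divides the level of purity by at most $q$. For a pure norm, \eqref{weyl} gives
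\begin{equation}\label{cellF}
\widehat{\nu\varpi}(\alpha)=\sum_{\den r\le R'}S^*(r)\hat\varpi(\alpha-r)+O(R'^{-1/5})\qquad(\exp(\Xi^6)\le R'\le R^{1/2}),
\end{equation}
and at most one term is non-zero.

A \emph{cell} consists of a modulus, a centre and a pure norm. We identify it with the probability measure $\pi\propto\nu\varpi$. A modulus $VW$ and pure norm $|\cdot|'$ \emph{refine $\pi$ with ratio $Y$} if $|Vv|\le|v|'/Y$. Writing $\pi_t$ for the refined cell with centre $t$, we have in total variation
\begin{equation}\label{tile}
\pi=\E_{t\sim\pi}\,\pi_t+O(T^2/Y+R_1^{-1/5}).
\end{equation}
This holds because $\varpi$ is nearly constant on each $\pi_t$, while by \eqref{cellF} the normalising constant of $\pi_t$ depends, up to the stated error, only on $t\bmod VW$. If $V=1$, we may instead draw $t$ from $\varpi$.

Some cell of rank $0$ gives $A$ density at least $T^{-3}$. Call a cell \emph{admissible} for $\pi_0$ if it is centred in the bulk of $\pi_0$ and refines it with ratio $T^{10}$, its rank and log-height are greater by at most $\Xi$, and its modulus is greater by a factor at most $\exp((\log R^+)^2)$. We harmlessly allow twice the bulk here. After at most $4L/\eta$ density increments we reach a cell $\pi_0$, of density $\delta\ge T^{-3}$, such that $F_0=1_A/\delta$ satisfies
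\begin{equation}\label{spread}
\pi(F_0)\le1+\eta\qquad\text{for every admissible }\pi .
\end{equation}

\section{The restriction estimate}\label{s:res}

We begin on the local model.

\begin{lemma}\label{local}
Consider a product of rings $\Z_p$ over odd primes $p\le y$, with Haar measure, and put $\hat u(r)=\int u(x)e(rx^2)\,dx$. Let $u,u_1,u_2$ have $L^2$-norm at most $1$ and be supported where $\sum_pv_p(x)\le1$. For $D\ge1$ put
\[
\tau(\zeta)=D^{-1}+D^{21}\max_{\den r\le D^{10}}|\hat u(\zeta+r)|^2 .
\]
Then
\begin{gather}
\sum_r\varsigma(r)^2|\hat u(\zeta+r)|^2\ll(\log y)^C\tau(\zeta),\label{loc1}\\
\sum_{r_1,r_2,r_3}|\hat u_1(r_1)\hat u_2(r_2)\hat u(r_3)|^2\prod_{i<j}\varsigma(r_i-r_j)\ll(\log y)^C\Big(\sup_\zeta\tau(\zeta)+\max_{p>D}\|u1_{p\mid x}\|_2^2\Big).\label{loc2}
\end{gather}
If $r_1,r_2$ are restricted to denominators at most $Q$, then $\zeta$ may be restricted to denominators at most $Q^2$.
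\end{lemma}

\begin{proof}
We suppress powers of $\log y$. Let $\E_n$ be conditional expectation given $x^2\bmod n$, and write $\E_n=\sum_{e\mid n}\Pi_e$ as a sum of orthogonal projections. Put $g_n(x)=p$ if $p\mid x$ and $p^2\mid n$, and $g_n(x)=1$ if there is no such prime. Parseval's identity and a count of square roots give
\begin{equation}\label{pars}
\|\E_nu\|_2^2\le\sum_{a\bmod n}|\hat u(a/n)|^2\le2^{\omega(n)}\int|\E_nu|^2g_n\le2^{\omega(n)}\int|u|^2g_n .
\end{equation}
Fix $q_0$ and put $\kappa(n)=C^{\omega(q_0)}q_0^{-1/2}\sum_{q:\,n\mid qq_0}C^{\omega(q)}/q$. Then
\[
\kappa(n)\ll C^{\omega(q_0)+\omega(n)}q_0^{-1/2}(n,q_0)/n,
\]
whence $\kappa(n)\ll n^{-1/3}$ and $\sum_pp\,\kappa(p^2)\ll1$. Bounding $g_n$ by $D$ unless $g_n>D$, we obtain
\begin{align}
\frac{C^{\omega(q_0)}}{q_0^{1/2}}\sum_q\frac{C^{\omega(q)}}q\sum_{qq_0r=0}|\hat u(\zeta+r)|^2
&\ll D\sum_n\kappa(n)\|\Pi_n(ue(\zeta x^2))\|_2^2+\sum_{p>D}p\,\kappa(p^2)\|u1_{p\mid x}\|_2^2\notag\\
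&\ll\tau(\zeta)+\max_{p>D}\|u1_{p\mid x}\|_2^2.\label{E2}
\end{align}
When $q_0=1$ the sum over $p$ is $O(1/D)$, which proves \eqref{loc1}.

Let $\mathcal C$ be the supremum of $\sum_r|\hat u(r)|^4$ over all such $u$ and all sets of primes up to $y$. It is finite by \eqref{pars}. We claim that
\begin{equation}\label{E1}
\sum_q\frac{C^{\omega(q)}}q\sum_{q(r_1-r_2)=0}|\hat u_1(r_1)\hat u_2(r_2)|^2\ll\mathcal C .
\end{equation}
Apply \eqref{pars} in the coordinates $p\mid q$, first to the sum over $r_1$ in a coset of $\frac1q\Z$ and then to the whole $q$-part of $r_2$. In the other coordinates use the definition of $\mathcal C$. This bounds the inner sum by $4^{\omega(q)}\mathcal C\iint|u_1(x)u_2(x')|^2g_q(x)g_{q^2}(x')$. Since $x$ and $x'$ each have at most one prime factor, $\sum_qC^{\omega(q)}g_q(x)g_{q^2}(x')/q\ll1$. This proves \eqref{E1}.

Given a triple, let $q_{ij}=\den(r_i-r_j)$ and $q_0=(q_{12},q_{13},q_{23})$. At each prime two of the $q_0r_i$ agree. Define $\zeta$ modulo $1/q_0$ by taking this majority at each prime, and put $q_i=\den(q_0(r_i-\zeta))$. Then $q_{ij}=q_0q_iq_j$, so
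\[
(q_{12}q_{13}q_{23})^{-1/2}=q_{12}^{-1}\cdot q_0^{-1/2}q_3^{-1}.
\]
Moreover $\zeta$ is determined by $r_1,r_2$ and the factorisation $q_{12}=q_0q_1q_2$. Summing over $r_3$ by \eqref{E2} and over $r_1,r_2$ by \eqref{E1} proves \eqref{loc2} with an extra factor $\mathcal C$.

Finally, $\sum|\hat u|^4$ is at most the norm of the positive semidefinite matrix with entries $|\hat u(r)\hat u(r')|\int e((r-r')x^2)\,dx$. The cube of that norm is at most the trace of the cube. Taking $D=1$ gives $\mathcal C^3\ll\mathcal C$, so $\mathcal C\ll1$.
\end{proof}

Now let $\nu_1,\dots,\nu_s$ be the measures for moduli $W/c_i$ and a common centre, so that \eqref{quad} becomes $v_1+\dots+v_s=0$. All functions $G$ are supported in the region where $\Phi$ is defined, and $\|G\|_\nu^2=\sum|G|^2/\nu$. A slightly wider bump may replace $\Phi$ when we majorise.

For a parameter $z\notin[P,2P]$ put $\cL=\log(zP)$, $z'=\exp(\log^8z)$ and $z^*=\exp(\log^{10}z)$. We assume $z^*\le Z^{1/2}$. A \emph{window} $\varpi$ is one of the following:
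\begin{itemize}
\item the \emph{global} window $\Phi/\sum\Phi$, for which $\Sigma(z)=\{\|\beta\|\le(\log z)^3/N\}$;
\item the weight of a pure norm, for which $\Sigma(z)=\Sigma_T$. Here the largest $z$ in use must satisfy $z\ge\exp(\Xi^6)$ and $z^*\le R^{1/2}$, and we use the local model $S^*$.
\end{itemize}
Let $\cR_z$ be the group of rationals with $z$-smooth denominator, and $\cR'_z$ those with denominator at most $z^{\log z}$. We say $\M$ is a set of \emph{arcs of level $z$ around $\Theta_0$} if
\[
\Theta_0+\cR'_z+\Sigma(z)\subset\M\subset\Theta+\cR'_z+\Sigma(z),\qquad|\Theta|\le z^{1/10}.
\]
Its measure is at most $\exp(\log^3z)/N$. Put
\[
\Sg_z=\sum_{r\in\cR_z}\prod_iS_i(r),\qquad I(\M,z)=\Sg_z^{-1}\int_\M\hat G_1\cdots\hat G_s .
\]
Each prime contributes a factor $1+O(1/p)$ to $\Sg_z$, except that in case (b) the primes of $\cD$ must be taken together. Their contribution is an average of non-negative densities over $(d_1,\dots,d_4)$, and is $\gg1$ because this holds for distinct $d_i$. Hence $\Sg_z\gg(\log z)^{-C}$.

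We transfer to the local model by duality, keeping only the primes up to $\max(z^*,2P)$. For $u\in L^2(\fw_0)$ write $\hat u(r)=\int u\fw_0e(rv)$. Lemma \ref{local} applies to $u\fw_0$ with a loss of $\cL^C$. By \eqref{weyl} or \eqref{cellF}, the Gram matrices of $\{e_r:\den r\le z'\}$ in $L^2(\nu\varpi)$ and $L^2(\fw_0)$ differ by $O(z^{*-1/10})$ in operator norm. By the Hahn--Banach theorem, for each $F$ and $\zeta$ there is therefore $u$ with
\begin{equation}\label{fib1}
\|u\|_2\le\|F\|_{L^2(\nu\varpi)},\qquad \hat u(r)=\widehat{F\nu\varpi}(\zeta+r)+O(z^{*-1/20}\|F\|_{L^2(\nu\varpi)})\quad(\den r\le z').
\end{equation}
Similarly, for $\beta,\beta'\in\Sigma(z^*)$, purity gives $\widehat{\nu\Phi}(r-r'+\beta-\beta')=S(r-r')\hat\Phi(\beta-\beta')+O(Nz^{*-1/5})$. By Parseval and the same duality, each $G$ has fibres $u_\beta$ with
\begin{equation}\label{fib2}
\int_{\Sigma(z^*)}\|u_\beta\|_2^2\,d\beta\ll\|G\|_\nu^2,\qquad\hat u_\beta(r)\approx\hat G(r+\beta)\quad(\den r\le z'),
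\end{equation}
the error being $O(z^{*-1/20}\|G\|_\nu)$ in $L^2$.

\begin{lemma}\label{move1}
Let $\M$ have measure at most $Q/N$, where $Q=\exp(\log^3z)$. Suppose that $\|F\|_{L^2(\nu\varpi)}\le1$ and $\|\widehat{F\nu\varpi}\|_\infty\le\epsilon$, where $1/z\le\epsilon\le2$. Then
\[
\int_\M|\hat G|^2|\widehat{F\nu\varpi}|^2\ll\cL^C\epsilon^c\|G\|_{\nu'}^2
\]
for any of our measures $\nu'$, provided that $\epsilon\le P^{-C}$, or $\|F\|_\infty^2\le\epsilon P$, or $\epsilon\ge1$.
\end{lemma}

\begin{proof}
Put $a=|\widehat{F\nu\varpi}|1_\M$. We must bound the positive semidefinite operator with kernel $a(\alpha)\widehat{\nu'\Phi}(\alpha-\alpha')a(\alpha')$. By \eqref{weyl}, we may truncate it to $\alpha-\alpha'=r+\beta$ with $\den r\le Q^{100}$ and $|\beta|\le\cL^C/N$. The error is $O(Q^{-20})$ in Hilbert--Schmidt norm. Call the truncated operator $B$.

Join $\alpha$ to $\alpha'$ when their difference has this form, and let $j=\lceil\log Q\rceil$. The kernel of $B^{2j}$ at $(\alpha,\alpha)$ involves only the ball of radius $j$ around $\alpha$. Hence
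\[
\|B\|^{2j}\le\operatorname{tr}B^{2j}\le Q^3\max\|B|_{\rm ball}\|^{2j-2}.
\]
A ball consists of points $\zeta+r+\beta$ with $\den r\le\exp(\log^7z)$ and $|\beta|\le\cL^C/N$. The operator decomposes according to the $W$-part of $r$, so we may assume that this is zero. On a ball, bound the untruncated operator by the cube root of the trace of its cube. By \eqref{fib1}, that trace is at most $\cL^C$ times a sum \eqref{loc2}, plus $O(Q^{-1})$. Take $D=\max(1,\epsilon^{-1/30})$.

It remains to treat the last term in \eqref{loc2}. It vanishes for the model $S^*$, and also if $D>2P$. If $\epsilon\ge1$ it is acceptable. Otherwise apply \eqref{fib1} to each $d\in\cD$ separately, which bounds it by $\cL^C\|F\|_\infty^2/P$.
\end{proof}

\begin{lemma}\label{move2}
Let $G_i=e_{-\theta_i}\nu_i\varpi$ for $i\ge3$. If $\M$ and $\M_0$ are arcs around $\theta_3$ of levels $z\ge z_0$, then
\[
I(\M,z)-I(\M_0,z_0)\ll\cL^Cz_0^{-c}\|G_1\|_{\nu_1}\|G_2\|_{\nu_2}.
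\]
\end{lemma}

\begin{proof}
Translate so that $\theta_3=0$. By \eqref{weyl} or \eqref{cellF}, both integrals are acceptably small unless $-\theta_i=r_i+\beta_i$ with $\den r_i\le z'^2$ and $\beta_i\in\Sigma(z^*)-\Sigma(z^*)$. In that case, by \eqref{fib2}, the integral over $\M$ is
\[
\int_{\Sigma(z^*)}\prod_{i\ge3}\hat\varpi(\beta+\beta_i)\sum_{\substack{\den r\le z'\\ r+\beta\in\M}}\hat u_{1,\beta}(r)\hat u_{2,\beta}(r)\prod_{i\ge3}S_i(r+r_i)\,d\beta
\]
with an acceptable error. By Cauchy--Schwarz and \eqref{loc1}, the part of the inner sum with $r$ in any given set is at most $\cL^C\|u_{2,\beta}\|_2(\sum\varsigma(r)^2|\hat u_{1,\beta}(r)|^2)^{1/2}$, the sum being over that set. The same holds with $u_{1,\beta}$ and $u_{2,\beta}$ exchanged.

We may change the range of $r$ to $\cR_z$ with relative error $\cL^Cz^{-c}$, for three reasons. If $\beta\notin\Sigma(z)$ then $|\hat\varpi(\beta)|\ll1/z$. The terms in $\cR_z\setminus\cR'_z$ are controlled by \eqref{pars} and Rankin's trick. By purity, the remaining $r$ lie in at most $z^{1/10}$ non-trivial cosets of $\cR_z$, and by \eqref{pars} each contributes $\cL^Cz^{-1/3}\|u_{1,\beta}\|_2^2$ to the last sum.

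Next replace $u_{1,\beta},u_{2,\beta}$ by their conditional expectations given the coordinates $p\le z_0$. The differences have vanishing coefficients on $\cR_{z_0}$, so \eqref{loc1} with $D=z_0^{1/10}$ bounds the error. The sum over $\cR_z$ now factors into a sum over $\cR_{z_0}$ and a sum over $z_0$-rough denominators. If all $r_i\in\cR_{z_0}$, the second factor is $\Sg_z/\Sg_{z_0}$. Otherwise it is $O(\cL^Cz_0^{-c})$, since Euler products give
\[
\sum_r\varsigma(r)^2\varsigma(r+r_0)^2\ll\cL^C(\den r_0)^{-1/2}.
\]
The same reasoning applied to $\M_0$ gives the same answer.
\end{proof}

\begin{proposition}\label{descent}
Let $G_i=F_i\nu_i\varpi$ with $|F_i|\le B$ for $i\ge3$. Let $\epsilon\le1/B$ satisfy $\epsilon\le P^{-C}$ or $\epsilon\ge P^{-c}$. There is a set $\Theta_\epsilon$ of size $O(\epsilon^{-4})$ such that, for arcs $\M,\M_0$ around $\Theta_\epsilon$ of levels $z\ge z_0\ge\epsilon^{-C}$,
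\[
I(\M,z)-I(\M_0,z_0)\ll(\cL B)^C\epsilon^c\|G_1\|_{\nu_1}\|G_2\|_{\nu_2}.
\]
\end{proposition}

\begin{proof}
For $i\ge3$, repeatedly subtract from $F_i$ its projection in $L^2(\nu_i\varpi)$ onto a character with which it correlates by more than $\epsilon$. After $O(B^2/\epsilon^2)$ steps we have a trigonometric polynomial $h_i$ with $\|F_i-h_i\|_2\ll B$, such that $(F_i-h_i)\nu_i\varpi$ has Fourier transform at most $\epsilon$. Let $\Theta_\epsilon$ be the set of negatives of the frequencies used. By Cauchy--Schwarz and Lemma \ref{move1}, pairing each of $G_1,G_2$ with a later factor, we may replace $F_i$ by $h_i$ in both integrals. Now apply Lemma \ref{move2} term by term.
\end{proof}

We also record the usual large values estimate. If $|F|\le B$ and $|\widehat{F\nu\varpi}|\ge\lambda$ at $n$ points that are $1/N$-separated, with $\varpi$ global, then $(\lambda n)^2\ll B^2\sum|\widehat{\nu\varpi}(\alpha-\alpha')|$, summed over pairs of these points. Hence, by \eqref{weyl},
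\begin{equation}\label{LV}
n\ll(PB/\lambda)^C\qquad(\lambda/B\ge Z^{-c}).
\end{equation}
This holds for a single $d\in\cD$ as well.

\section{Configuration control}\label{s:conf}

Put $Q=P\log X$ and use the global window. The aim of this section is the following.

\begin{proposition}\label{top}
Let $G_i=F_i\nu_i\varpi$, with $F_i$ supported on $A$ and $|F_i|\le P$. In case (b), suppose that $\nu_1$ is formed from one half of $\cD$ and $\nu_2,\nu_3,\nu_4$ from the other. Let $z=\exp(\log^CQ)$ with $C$ large. Around any $\Theta_0$ with $|\Theta_0|\le z^{1/20}$ there are arcs $\M$ of level $z$ with $|I(\M,z)|\le1/(QN)$.
\end{proposition}

For $s\ge5$ this is short. There are $O(X^{s-5/2+\varepsilon})$ $K$-trivial solutions in $[2X]^s$ \cite[Lemma 7.1]{BP}, so $\int_0^1\prod\hat G_i\ll X^{-1/3}/N$. By Hua's lemma, the set where $|\hat G_3|\le\lambda$ contributes $O(\lambda Q^C/N)$ in absolute value. Take $\lambda=Q^{-C'}$ and use \eqref{LV} to cover the complementary set by arcs.

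Now let $s=4$, and order the variables so that $c_1+c_2\ne0$. As $\mathbf 1=(1,1,1,1)$ is isotropic, there are rational coordinates $(n,\ell,m_1,m_2)$, equal to $(1,0,0,0)$ at $\mathbf 1$, in which \eqref{quad} reads
\begin{equation}\label{herm}
n\ell=m_1^2-d_0m_2^2 .
\end{equation}
Let $C_0$ be a high power of an integer divisible by $2d_0$ and by all primes at which this change of variables is singular. The \emph{natural measure} on the cone \eqref{quad}, at any place, is the one defined by its Leray form.

\begin{lemma}\label{param}
Let $\chi(b_0)=1$. There are a quadratic map $\mathbf p$ onto a dense subset of the cone, a smooth weight on $\mathbb R^4$, and a residue class of $\Z^4$ modulo a power of $C_0$ on which $\mathbf p$ is integral, with the following property. The images under $\mathbf p$ of the resulting local measures are positive multiples of the natural measures on a real neighbourhood of $\mathbf 1$, on $x\equiv b_0\mathbf 1\pmod{C_0}$, and on the primitive points at each $p\nmid C_0$.
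\end{lemma}

\begin{proof}
Choose a prime $l\equiv b_0\pmod{C_0}$ and an ideal $\mathfrak l$ of norm $l$ in $\Z[y]/(y^2-d_0)$. For $u=(\xi,\xi')\in\mathfrak l^2$ put $(n,\ell,m_1+m_2y)=(\xi\bar\xi,\xi'\bar\xi',\xi\bar\xi')/l$. This is a submersion onto the cone at $(l,0)$, whose image is $l\mathbf 1$. Since $b_0/l$ is a square at each $p\mid C_0$, the submersion theorem and homogeneity deal with these primes and with the real place, after replacing $C_0$ by a power. At other primes $\mathfrak l$ is principal, and $\mathbf p$ is equivariant for $\mathrm{GL}_2$ of the local quadratic ring. This group is transitive on primitive Hermitian matrices of rank one and preserves both measures.
\end{proof}

\subsection*{A measure on solutions}
The matrices $\left(\begin{smallmatrix}a&-c_2b\\c_1b&a\end{smallmatrix}\right)$ form a quadratic ring $\mathcal O$. Each multiplies $c_1x_1^2+c_2x_2^2$ by its norm $a^2+c_1c_2b^2$. Define $\mathcal O'$ similarly from $c_3,c_4$. Put $k=\lceil(\log X)^{1/4}\rceil$ and $B=\exp((\log X)^{1/2})$.

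Take $\upsilon\equiv1\pmod{C_0}$ in $\mathcal O\otimes\mathcal O'$, within $\sqrt B/k^2$ of $\sqrt B$. Its relative norms $\kappa\in\mathcal O$ and $\kappa'\in\mathcal O'$ have a common norm $n$. By the fundamental lemma, $n$ is $B^c$-rough for at least $B^2(\log X)^{-C}$ choices of $\upsilon$. Each such $n$ arises $O(1)$ times, since it has $O(1)$ prime factors and only $O(1)$ units are near $1$. We obtain a set $\mathcal N$ of at least $B^2(\log X)^{-C}$ squarefree $B^c$-rough integers. For each we fix $\kappa_n,\kappa'_n$ of norm $n$, within $O(B/k^2)$ of $B$.

Choose $n_1,\dots,n_k\in\mathcal N$ at random, and put $M=\prod n_j=X^{o(1)}$. Let $\mu$ be the product of the $\kappa_{n_j}$, each conjugated with probability $1/2$. Form $\mu'$ from the $\kappa'_{n_j}$ with independent conjugations. Choose $u$ according to Lemma \ref{param}, at the scale for which $\mathbf p(u)=(\alpha,\alpha')$ is near $\sqrt{t/M}\,\mathbf 1$. Then $x=(\mu\alpha,\mu'\alpha')$ solves \eqref{quad}. Put $\Lambda(f_1,\dots,f_4)=\E\prod f_i(x_i)$. For fixed $\mu,\mu'$, the $K$-trivial solutions lie on a hypersurface in $u$, so they have probability $O(X^{-1/3})$.

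Put $Y=X/B^k$ and $n=c_1\alpha_1^2+c_2\alpha_2^2\ne0$. A given $\alpha$ has $O(d(n))$ partners $\alpha'$, where $d$ is the divisor function. Each $(\alpha,\alpha')$ has $O(d(n))$ preimages $u$, because the ideal generated by $\xi,\xi'$ has norm dividing a bounded multiple of $n$ and determines $u$ up to $O(1)$ choices. Hence $\sum_\alpha\mathbb P(\alpha)^2\ll(\log X)^CY^{-2}$.

Apply Cauchy--Schwarz in $(n_1,\dots,n_k,\alpha)$, which duplicates $\mu$. Write the two copies as $\gamma\beta$ and $\gamma\bar\beta$, where $\beta$ collects the factors on which they differ. Put $(L_1,L_2)=\gamma\beta\alpha$ and $(L_3,L_4)=\gamma\bar\beta\alpha$. For functions on $[2X]$ we obtain
\begin{equation}\label{CS}
|\Lambda|^2\ll(\log X)^C\|f_3\|_\infty^2\|f_4\|_\infty^2\Big(\max|\mathcal S(f_1,f_2,\bar f_1,\bar f_2)|+2^{-k}\|f_1\|_\infty^2\|f_2\|_\infty^2\Big),
\end{equation}
where
\[
\mathcal S(f_1,\dots,f_4)=\E_{\beta,\gamma}\,Y^{-2}\sum_{\alpha\in\Z^2}\prod_if_i(L_i).
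\]
The maximum is over the ways of dividing the factors between $\beta$ and $\gamma$, with both non-empty. We have also discarded the event that $M$ is not squarefree, so the $L_i$ are primitive forms in $\alpha$.

The distribution of $(\beta,\gamma)$ has two properties, relative to the uniform distribution on its natural box.
\begin{enumerate}
\item[(D1)] Its density is at most $(k\log X)^{Ck}=B^{o(1)}$. Indeed $(\beta,\gamma)$ determines $M$, which has $O(k)$ prime factors.
\item[(D2)] Modulo any $q\le B^c$, and at relative resolution $B^{-c}$, its density is at most $(\log X)^C$. To see this, fix all but one factor of each of $\beta$ and $\gamma$.
\end{enumerate}

\subsection*{An inverse theorem}
Here $\log X\le Q'\le Q^\#$, and $L^p$-norms are normalised on $[2X]$. We quote the following.
\begin{itemize}
\item \emph{Concatenation} \cite[Corollary 6.2]{KKL}. Let $|f|\le1$. Suppose that the box norm of $f$ along multisets $H_{1,i},H_{2,i},H_{3,i}$ is at least $1/Q'$ on average over $i$. Then for some bounded $t$, its box norm along all the $H_{j,i_a}+H_{j,i_b}$ with $j\le3$ and $a<b\le t$ is at least $Q'^{-C}$ on average over $i_1,\dots,i_t$.
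\item \emph{Inverse theorem} \cite{LSS}. If $|f|\le1$ has $U^t$-norm at least $1/Q'$, then $f$ has correlation $1/Q'^\#$ with a nilsequence of bounded degree, dimension $(\log Q')^{O(1)}$, and complexity and Lipschitz norm $Q'^\#$.
\item \emph{Equidistribution} \cite{Leng}. Suppose such a nilsequence $F(g\Gamma)$, on a $j$-step group and with non-zero vertical frequency $\xi$, has mean at least $1/Q'^\#$ on a sufficiently large box. Then there are horizontal characters $\psi$ of size $Q'^\#$ with $\|\psi\circ g\|_{C^\infty}\le Q'^\#$, such that $\xi$ kills all commutators of $j$ elements of their joint kernel. Given such characters, $g$ is the product of a $Q'^\#$-smooth sequence, a sequence in the joint kernel and a $Q'^\#$-rational sequence \cite[Lemma A.1]{Leng}.
\end{itemize}
Call a polynomial \emph{$Q'$-major} if, for some $q\le Q'$, its coefficient of each degree $j\ge1$ satisfies $\|q\theta_j\|\le Q'/X^j$.

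\begin{lemma}\label{vino}
Let $P_1,\dots,P_4$ be real polynomials of bounded degree. Suppose that, with probability at least $1/Q'$, each coefficient of degree $j\ge1$ of $\sum P_i(L_i)$, as a polynomial in $\alpha$, is within $Q'/Y^j$ of an integer. Then for some $\theta$ the polynomials $P_i-\theta c'_ix^2$ are $Q'^C$-major, where $(c'_i)=(c_1,c_2,-c_1,-c_2)$.
\end{lemma}

\begin{proof}
Suppose first that $(\beta,\gamma)$ is uniform. Vinogradov's lemma \cite[\S2]{MSTT} says that a polynomial within $\epsilon$ of an integer on a proportion $1/Q'$ of a long interval has, after multiplication by some $q\le Q'^C$, smoothness norm at most $Q'^C\epsilon$. Apply it in each coordinate of $(\beta,\gamma)$. The conclusion follows because the only linear relation among the polynomials $L_i^j$ is $\sum c'_iL_i^2=0$.

In general, (D1) gives the conclusion with $B^{o(1)}$ in place of $Q'^C$. Up to a constant factor, the hypothesis then depends only on $(\beta,\gamma)$ modulo some $q\le B^{o(1)}$ and at resolution $B^{-c}$. By (D2) it holds with probability $Q'^{-C}$ for the uniform distribution.
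\end{proof}

\begin{lemma}\label{inv}
If $\|f\|_2\le1$, $\|f\|_\infty\le Q^\#$, $|f_2|\le1$ and $|\mathcal S(f,f_2,\bar f,\bar f_2)|\ge1/Q'$, then $f$ has correlation at least $1/Q'^\#$ with some $e(\theta x^2)1_{x\equiv b\,(q)}$, where $q\le Q'^\#$.
\end{lemma}

\begin{proof}
For fixed $\beta,\gamma$, each $L_i$ takes any given value $O(Y^2/X)$ times. If $\beta$ has coordinates $(a,b)$, then up to sign the determinants of pairs of forms are the norm of $\gamma$ times $a^2\pm c_1c_2b^2$, $2c_1ab$ or $2c_2ab$. By (D2) we may discard the parameters for which one of them is below $M/Q'^C$.

Let $q,q'$ be independent copies of one determinant. For uniform parameters, divisor bounds give $\E\sum_{d\mid(q,q')}d\ll(\log X)^C$. By (D1) and (D2), in our distribution $(q,q')>B^c$ has probability $O(B^{-c/2})$, and on the complement $(q,q')$ has mean $O((\log X)^C)$.

Define $\mathsf D=\mathsf D(f_2,f_3,f_4)$ by $\mathcal S=\E_xf_1\mathsf D$. For fixed parameters, $(L_1,L_i)$ ranges over a lattice of index $q$. Expanding the square, and taking the other two functions to be $1$-bounded, we get
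\begin{equation}\label{L12}
\|\mathsf D\|_\infty\ll\|f_i\|_\infty,\qquad\|\mathsf D\|_2\ll Q'^C\|f_i\|_1+B^{-c}\|f_i\|_\infty\qquad(i=2,3,4).
\end{equation}
Thus we may truncate the third argument of $\mathcal S$ at height $Q'^C$. It suffices to show that, for bounded inputs, $\mathsf D$ is within $1/Q'$ in $L^2$ of a combination of the stated functions with coefficient sum $Q'^\#$. We allow $Q'$ to grow to $Q'^\#$ a bounded number of times.

\emph{Reduction to nilsequences.} Suppose that $|\mathcal S|\ge1/Q'$ for $1$-bounded inputs. Three applications of Cauchy--Schwarz, along the kernels of the other forms, show that each $f_i$ has large average box norm along three progressions $q\cdot[\pm X/M]$. Here $q$ runs over the determinants involving $L_i$. The multiset $q\cdot[\pm X/M]+q'\cdot[\pm X/M]$ has density $O(Q'^C(q,q')/X)$. Concatenation, Markov's inequality and Cauchy--Schwarz therefore give $\|f_i\|_{U^t}\ge Q'^{-C}$ for a bounded $t$, so $f_i$ correlates with a nilsequence.

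Let $\|f_i\|_*$ be the supremum of $\|\mathsf D\|_2$ over $1$-bounded choices of the other inputs. We claim that every $1$-bounded function is within $1/Q'$ in this seminorm of a combination of nilsequences with coefficient sum $Q'^\#$. If not, Hahn--Banach gives $\phi$ with $\|\phi\|_1\ge1$, with dual norm at most $Q'$, and with correlation below any prescribed $1/Q'^\#$ with all these nilsequences. By \eqref{L12}, $\phi$ is within $B^{-c}Q'$ in $L^1$ of a function $\phi_1$ bounded by $Q'^C$. Pairing $\phi$ with $\phi_1$ gives $\|\phi_1\|_*\gg1/Q'$. Then $\phi_1$ correlates with a nilsequence, a contradiction.

Treating the inputs in turn, we may assume that they are nilsequences $\phi_2,\phi_3,\phi_4$ with vertical frequencies. If $\|\mathsf D\|_2$ is not small enough to ignore, the argument just given supplies a nilsequence $\phi_1$ with $|\mathcal S(\phi_1,\dots,\phi_4)|\ge1/Q'$. We absorb the cut-offs to $[2X]$ into the nilsequences by Lipschitz approximation.

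\emph{Reduction of the step.} Let $j\ge2$ be the largest step of the underlying groups $G_i$. Apply the equidistribution theorem on $G_1\times\dots\times G_4$, in the variable $\alpha$, for each suitable $(\beta,\gamma)$. By pigeonholing, the same characters occur with probability $1/Q'^\#$. Let $V$ be their span.

If $\psi=(\psi_1,\dots,\psi_4)\in V$ is integral of size $Q'^\#$ and has $\psi_2=0$ or $\psi_3=0$, then Lemma \ref{vino} shows that $\psi_1\circ g_1$ is $Q'^\#$-major. By Cramer's rule, such $\psi$ span both of these subspaces of $V$. Let $G'\le G_1$ be the joint kernel of the resulting $\psi_1$. By duality, each element of $G'$ extends to an element of $V^\perp$ supported on the factors $1,2$, and to one supported on the factors $1,3$. Use these two extensions in the first two places of a commutator. That commutator lies in $G_1$, so the vertical frequency of $\phi_1$ kills all commutators of $j$ elements of $G'$.

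By the factorisation quoted above, $\phi_1$ is close, on each of $Q'^\#$ progressions, to a nilsequence of step less than $j$. Thus $\phi_1$ is approximated in $L^1$ by a combination of such nilsequences. The same holds for every $\phi_i$ of step $j$. By \eqref{L12} and induction, we may assume that $\phi_i=e(P_i)$ for polynomials $P_i$.

\emph{Polynomial phases.} Weyl's inequality and Lemma \ref{vino} make each $P_i-\theta c'_ix^2$ major. Hence $\mathsf D$ is $e(-\theta c_1x^2)$ times a dual function whose inputs are nearly invariant under short shifts by multiples of some $q\le Q'^\#$. As $L_1$ is primitive, shifting $\alpha$ shows that this dual function has the same property. It is therefore close to a combination of indicator functions of progressions of difference $q$. Finally, the indicator function of an interval is approximated by a trigonometric polynomial in $x^2$.
\end{proof}

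\begin{proof}[Proof of Proposition \ref{top} for $s=4$]
Identify $G_i$ with the function $f_i(x)=NG_i(v)/X$, which is bounded by $Q^C$. Since $A$ is free, $\Lambda(f_1,\dots,f_4)\ll X^{-1/4}$.

On $A$ we have $\nu_i\ll(\log X)\nu_i^0$. Run the greedy algorithm of Proposition \ref{descent} in $L^2(\nu_i^0\varpi)$, using the functions in Lemma \ref{inv}. This gives approximants $h_i\nu_i^0\varpi$ to $G_i$, with residuals bounded by $Q^C$ in $L^2$. Choose the accuracies in turn, each small in terms of the size of the earlier approximants. Then \eqref{CS}, Lemma \ref{inv} and their symmetric versions let us replace each $G_i$ by its approximant in $\Lambda$, with error $Q^{-C'}$ for any desired $C'$. The coefficient sums are $Q^\#$.

We next evaluate $\Lambda$ on $e_{-\theta_i}\nu_i^0\varpi$, where we may take $\theta_3=0$. Fix $\mu,\mu'$, and treat the roughness conditions by the fundamental lemma as in \eqref{weyl}. The four quartics $x_i^2$ in $u$ satisfy just one linear relation. By Weyl's inequality, the average is $O(Z^{-c})$ unless $-\theta_i=r_i+\beta_i$ with $\den r_i$ and $N|\beta_i|$ both $X^{o(1)}$.

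Such a representation is unique and independent of $\mu,\mu'$. With probability $1-O(B^{-c})$, the integer $M$ is coprime to its denominators. The average then factors into local integrals. A prime above $Z$ in a denominator contributes $O(Z^{-c})$. At the primes up to $Z$ only primitive points occur, since in case (b) the variables use different halves of $\cD$. At these places and at infinity, $(\mu,\mu')$ preserves the measures of Lemma \ref{param}, after rescaling at infinity. Fourier inversion gives
\[
\Lambda=\lambda_0N\,\Sg_Z^{-1}\sum_{r\in\cR_Z}\prod_iS_i(r+r_i)\int\prod_i\hat\varpi(\beta+\beta_i)\,d\beta+O(Z^{-c}),
\]
where $\lambda_0\ge Q^{-C}$ is independent of the $\theta_i$. The computation in Lemma \ref{move2} shows that this is $\lambda_0NI(\M,z)+O(z^{-c})$, for any arcs $\M$ of level $z$ around $\theta_3$.

A factor $1_{x\equiv b\,(q)}$ simply enters the local integrals. These are invariant under $x_i\mapsto-x_i$ at each $p\nmid C_0$, as are those in \eqref{weyl}. We may therefore average each such factor over the sign changes, obtaining a trigonometric polynomial $\tilde h_i$ in $v$. This alters $\Lambda$ and the Fourier transform of $h_i\nu_i^0\varpi$ by $O(Z^{-c})$. Pairing with $\tilde h_i$ shows that $\|\tilde h_i\|_2\le\|h_i\|_2+o(1)$.

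Choose $\M$ around $\Theta_0$ and the negatives of the frequencies of $\tilde h_3$. Then $I(\M,z)\ll Q^{-2}/N$ for the approximants, and Lemma \ref{move1} lets us return to the $G_i$.
\end{proof}

\section{Fourier decay}\label{s:dec}

In this section \emph{negligible} means $O(\exp(-\Xi^2))$. We use functions $F\in\{1,F_0,F_0-1\}$. They satisfy $|F|\le T^3$, and $\pi(|F|)\le3$ on admissible cells.

Fix a modulus $W$ and a pure norm. Let $\mathcal Q$ be the group of rationals with squarefree denominator coprime to $W$. Put $\rho(q)=\prod_{p\mid q}2p^{-1/2}$, and let $\rho(r)=\rho(\den r)$ on $\mathcal Q$ and $\rho(r)=0$ otherwise. This is a positive definite function. Define
\[
\varrho(\xi)=\sum_{\den r\le R_1}\rho(r)\hat\varpi(\xi-r),\qquad\sE\sum_\xi c_\xi e_\xi=\sum_\xi c_\xi\varrho(\xi).
\]
In several variables, apply $\sE$ to each. By \eqref{cellF}, $|\pi(e_\xi)|\le\varrho(\xi)$ up to a negligible error. The functional $\sE$ need not come from a measure, but it has a Cauchy--Schwarz inequality.

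\begin{lemma}\label{pcs}
Let $\phi_1,\phi_2$ be trigonometric polynomials in at most $\Xi^{1/3}$ variables. Suppose that their coefficients are non-negative, with number and sum at most $e^\Xi$. Then, up to a negligible error,
\[
\sE(\phi_1\bar\phi_2)^2\le(1+\Xi^{-1/2})\,\sE|\phi_1|^2\,\sE|\phi_2|^2 .
\]
\end{lemma}

\begin{proof}
Form a graph on all the frequencies occurring, joining two if their difference lies in $r+\Sigma_T$ with $\den r\le\exp(9\Xi^2)$. For other pairs $\varrho(\xi-\xi')$ is negligible, even after summation. On a ball of radius $\Xi^3$ around $\zeta$, write $\xi=\zeta+r+\beta$. Purity gives $\varrho(\xi-\xi')=\rho(r-r')\hat\varpi(\beta-\beta')$, which is positive semidefinite.

For each $\xi$, let $p_\zeta(\xi)$ be the probability distribution on $\zeta$ proportional to $e^{-\operatorname{dist}(\zeta,\xi)/\Xi}$, cut off at distance $\Xi^3$. Then $\varrho(\xi-\xi')\sum_\zeta\sqrt{p_\zeta(\xi)p_\zeta(\xi')}$ is positive semidefinite and at most $\varrho(\xi-\xi')$. On edges it is at least $(1-O(1/\Xi))\varrho(\xi-\xi')$. Apply Cauchy--Schwarz to its tensor power.
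\end{proof}

For squarefree $V$ coprime to $W$, \emph{pinning $V$} means passing to the multiples of $V$. The kernel becomes
\[
\varrho_V(\xi)=\sum_{r\in\mathcal Q,\ \den(Vr)\le R_1}\rho(Vr)\hat\varpi(\xi-r),
\]
which increases as $V$ acquires more primes. We write $\sE_V$ for the corresponding functional.

Let $k\asymp L$ be even, with $k\ge20L$. Suppose that $|\pi(Fe_\theta)|\ge\lambda\ge J^{-C}$ on a multiset $\Delta$ of at most $J$ frequencies, with $\pi$ admissible. Put $\phi=\E_{\theta\in\Delta}\cos2\pi\theta v$. We call $m=(\lambda/8+\phi)^k$ a \emph{state}, and put $h_V(\theta)=\sE_V(me_\theta)/\sE_Vm$.

H\"older's inequality, applied to $\phi$ with suitable phases inserted, gives $\sE_V\phi^k\ge(\lambda/4)^k$. So in the binomial expansion of $\sE_Vm$ the term of degree zero is at most half the total. Since $\binom k{j-1}\ge\frac1k\binom kj$, it follows that for every $V$
\begin{equation}\label{state}
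J^{-Ck}\le\sE_Vm\ll2^k,\qquad\E_{\theta\in\Delta}h_V(\theta)\ge\lambda/(16k).
\end{equation}
Call $\xi$ \emph{trivial} on a refinement if $e_\xi=1+O(J^{-100})$ on its bulk.

\begin{lemma}\label{grid}
Fix a pure norm, possibly obtained by pinning, and a state for it. Let $|\Delta|\le J$ and $0<\sigma\le J$, and suppose that $\gamma=\sigma\sum_{\theta\in\Delta}h(\theta)^2\ge\gamma_0$. There is a refinement with ratio $J^{100}$ for which
\[
\sigma\,\#\{\theta\in\Delta\text{ trivial}\}\gg\gamma\quad\text{or}\quad\sigma^2\,\#\{(\theta,\theta')\in\Delta^2:\theta-\theta'\text{ trivial}\}\gg\gamma/\gamma_0 .
\]
The rank and log-height increase by at most $\Xi^{1/2}$, and the modulus by a factor at most $\exp(\log^2R)$.
\end{lemma}

\begin{proof}
Put $\epsilon=\gamma_0/(1+\gamma)$, $\kappa=\epsilon\gamma$ and $\Psi=|1+\epsilon\sigma\sum_\Delta e_\theta|^2$. Thus $\gamma_0^2/2\le\kappa\le\gamma_0$ and
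\[
\sE\,m(u)m(v)\Psi(u-v)\ge(1+2\kappa)(\sE m)^2.
\]
Let $\ell\asymp L^5/\kappa$ be a power of two, and put $\Pi=\prod_{i,j\le\ell}\Psi(u_i-v_j)$. Both $m$ and $\Pi$ are squared moduli of polynomials with non-negative coefficients. Apply Lemma \ref{pcs} $\log_2\ell$ times in $u$, with weight $m$, and then as many times in $(v_1,\dots,v_\ell)$. This gives
\[
\sE\Big(\Pi\prod_im(u_i)m(v_i)\Big)\ge(1+1.9\kappa)^{\ell^2}(\sE m)^{2\ell}.
\]
By the same lemma, multiplying $\Pi$ by a character at most doubles $\sE\Pi$. Hence \eqref{state} gives $\sE\Pi\ge(1+1.5\kappa)^{\ell^2}$.

\emph{Passing to a measure.} The frequencies $(\xi_i)$ of $\Pi$ have sum zero. By purity, the rationals $r_i$ in a non-zero term of $\prod\varrho(\xi_i)$ also have sum zero. Each prime in their common denominator $q$ therefore occurs at least twice, so $\prod\rho(r_i)\le4^{\omega(q)}/q$. Thus, up to an error $O(1)$,
\[
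\sE\Pi\le2\sum_{q\le J^{C\ell^2}}\frac{4^{\omega(q)}}q\,\E_q\Pi,
\]
where $\E_q$ draws all variables from $\varpi$ conditioned on $q\mid v$. Pin a suitable $q$. With variables now drawn from the new weight $\varpi$, we have $\E\Pi\ge(1+\kappa)^{\ell^2}$.

\emph{Sifting.} Put $J'=J^{C\ell^2}$. Multiply in the factors of $\Pi$ one at a time, stop at the first $j\ge1$ for which the mean reaches $(1+\kappa)^j$, and fix the other variables. This gives $0\le a,b\le J'$ with
\[
\E\,a(u)b(v)\big(\Psi(u-v)-1-\kappa/2\big)\ge\kappa/2.
\]
Normalise $b$ to have mean $1$, and put $\psi(u)=\E_vb(v)\Psi(u-v)$. Then $\psi\ge1+\kappa/2$ with probability at least $J'^{-C}$. So $\E\psi^p\ge4(1+\kappa/3)^p$ for some integer $p\ll\kappa^{-1}\log J'$, which we take large.

Round $N$ to an integer and the frequencies of the norm to multiples of $1/N$, and adjoin $1/N$. Choose regular Bohr sets $B_1\supset B_2\supset B_3$ in $\Z/N\Z$ with these frequencies. Each is narrower than the last by a factor about $T$, and $B_1$ lies in $\{|v|\le T^{-2}\}$. For some $u_0$,
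\[
\E_{x\in B_1,\,y\in B_2}\psi(u_0+x-y)^p\ge(1+\kappa/3)^p .
\]
A change of variables writes $\psi(u_0+x-y)$ as an average of products of a function of $x$ and a function of $y$, each between $0$ and $J'^C$. Expand the $p$th power and pass to level sets. The terms with $\psi<1+\kappa/4$ make up at most $\kappa/200$ of the mean. Hence there are $A_i\subset B_i$, of relative density at least $J'^{-Cp}$, such that all but a proportion $\kappa/50$ of $A_1\times A_2$ has $u_0+x-y$ in
\[
\mathcal Y=\{\psi\ge1+\kappa/4\}\cap(u_0+B_1-B_2).
\]
Discarding the worse half of $A_1$, we may assume that $|A_1|\le|\mathcal Y|$.

We now use \cite[Theorem 5.4]{SS}. Suppose $B_3$ is regular of rank $d$, with $|B_3-A_2|\le Q'|A_2|$ and $|A_1|\le|\mathcal Y|\le Q'|A_1|$. Then there is a regular sub-Bohr set $B'$ whose elements change $1_{A_1}*1_{-A_2}*1_{-\mathcal Y}$ by at most $\epsilon'|A_1||A_2|$ under translation. Its rank is greater by $d'\ll\epsilon'^{-2}\log^4(2Q'/\epsilon')$, and its radius is smaller by a factor at most $Q'^{1/2}d^2d'/\epsilon'$.

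Take $\epsilon'=\kappa/50$. Then $\psi$, and hence $\Psi$, has mean at least $1+\kappa/10$ on some translate of $B'$. Writing $\mu$ for the uniform measure on $B'$, we obtain
\[
2\epsilon\sigma\sum_\theta|\hat\mu(\theta)|+\epsilon^2\sigma^2\sum_{\theta,\theta'}|\hat\mu(\theta-\theta')|\ge\epsilon\gamma/10 .
\]
Adjoin the new frequencies to the norm, increase its height, and purify. By regularity of $B'$, we can arrange that every $\xi$ with $|\hat\mu(\xi)|\ge J^{-10}$ is trivial. The increases in rank and log-height are polynomial in $L/\gamma_0$.
\end{proof}

Put $Q_0=\exp(L^7)$. A set $\Delta$ of at most $J$ frequencies is \emph{clean} for a norm if it is partitioned into families with the following properties. Differences within a family lie in $\mathcal Q$ and have denominator at most $Q_0$. For $\theta,\theta'$ in different families, $|\pi(e_{\theta-\theta'})|\le J^{-30}$ on cells with this norm.

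\begin{proposition}\label{spec}
Let $\pi,\pi'$ be admissible cells with the same norm, whose moduli have the same prime factors. Suppose that the norm is pure to level $(R^+)^{2/3}$, and that each bound defining admissibility holds with half its allowance to spare. If $\Delta$ is clean, then
\[
\sum_{\theta\in\Delta}|\pi(Fe_\theta)|^2|\pi'(F'e_\theta)|^2\lesssim\tau+\gamma_0,
\]
where $\tau=3\eta-\pi(F)$ if $F=F_0-1$, and $\tau=1$ otherwise.
\end{proposition}

\begin{proof}
By dyadic pigeonholing, assume that $|\pi(Fe_\theta)|^2\ge a\ge J^{-2}$ and $|\pi'(F'e_\theta)|\ge\lambda_0\ge J^{-1}$ on $\Delta$. We must bound $\gamma_*=a\lambda_0^2|\Delta|$. All primes pinned in Steps 1--3 lie in $(w,Q_0]$. A \emph{$V$-class} of a set is its intersection with a family and a coset of $\frac1V\Z$.

We need one preliminary bound. If $\omega(V)\le w^{1/6}$, then $j$ frequencies in a $V$-class have Gram matrix of norm
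\begin{equation}\label{gram}
O(j^{1/3})
\end{equation}
on a cell. Indeed, split the matrix $(S^*(\theta-\theta'))$ according to the denominator $q\mid V$. The $q$th piece is a compression of multiplication by a function bounded by $2^{\omega(q)}$, and has entries at most $\rho(q)$. So its norm is at most $\min(2^{\omega(q)},j\rho(q))\le j^{1/3}\prod_{p\mid q}2p^{-1/6}$. Now sum over $q$.

\emph{Step 1: a state that is stable under pinning.} A \emph{configuration} consists of a modulus $V$, a set $\Delta'\subset\Delta$ whose $V$-classes all have size $j$, and a number $\lambda$. We require that the Fourier coefficients of $F'$, on one residue class of $\pi'$ modulo $V$, are at least $\lambda$ on $\Delta'$. Its \emph{value} is $\lambda^2|\Delta'|j^{-1/3}$.

Start with $(1,\Delta,\lambda_0)$. Whenever adjoining at most $E^3$ primes to $V$ permits a configuration of twice the value, pass to it. This stops after $O(\log J)$ steps. Form the state $m$ of the final configuration. By \eqref{state}, we can adjoin at most $E^3$ primes, obtaining $V_1$, so that adjoining any further $E^2$ primes at most doubles $\sE_{V_1}m$.

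By \eqref{state} and pigeonholing, there is $\Delta''\subset\Delta'$ whose $V_1$-classes each consist of $j'$ $V$-classes, with $h_{V_1}\ge\lambda'$ on $\Delta''$ and $\lambda'|\Delta''|\gtrsim\lambda|\Delta'|$. By \eqref{gram} and Bessel's inequality, the Fourier coefficient of $F'$ at each point of $\Delta''$ has mean square $\gg j'^{2/3}\lambda^2$ over the residue subclasses modulo $V_1$. Pigeonholing gives a configuration of value $\gtrsim j'^{2/3}\lambda^2|\Delta''|(jj')^{-1/3}$. The stopping rule yields $|\Delta''|j'^{1/3}\lesssim|\Delta'|$, and so
\[
\lambda'^2|\Delta''|(jj')^{-1/3}\gtrsim\lambda^2|\Delta'|j^{-1/3}.
\]
Rename $V_1,\Delta'',\lambda',jj'$ as $V,\Delta,\lambda,j$. Then $\omega(V)\le E^4$, we have $h_V\ge\lambda$ on $\Delta$, and $a\lambda^2|\Delta|j^{-1/3}\gtrsim\gamma_*$.

Call the $V$-classes \emph{points}. Let $\mathcal C$ be a set of points in one $Vq$-class, and let $n_d$ be the largest number of them in a $Vd$-class. Factoring $\rho$ in the definition of $\varrho_V$, and using stability, gives
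\begin{equation}\label{gain}
\sum_{\theta\in\mathcal C}h_V(\theta)\le2h_{Vq}(\mathcal C)\sum_{d\mid q}\rho(d)n_d .
\end{equation}
The same holds with a larger pinned modulus in place of $V$.

\emph{Step 2: large classes.} Repeatedly remove a \emph{block}: a $Vq$-class of the remaining points for which $\rho(q)$ times the number of points is maximal. Necessarily $q\le J^3$. Group the blocks according to $q$ and the range $[n,2n)$ containing their number of points.

Apply maximality to the first block of a group. It shows that any $Vd$-class contains at most $2n\rho(q)/\rho(d)$ points of that group. This has two consequences. First, \eqref{gain} gives
\[
h_{Vq}\ge\lambda_1:=\lambda/(2^{\omega(q)+2}\rho(q))
\]
on the group. Second, for $d$ coprime to $Vq$, a $Vqd$-class contains at most $2/\rho(d)$ of its blocks. Since $\sum_{q\le J^3}12^{\omega(q)}\rho(q)^2\lesssim1$, some group $\Delta_1$ satisfies
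\[
a\lambda_1^2|\Delta_1|\,j^{-1/3}3^{-\omega(q)}\gtrsim\gamma_* .
\]

\emph{Step 3: small classes.} For a block of $\Delta_1$, let $j_d$ be the number of blocks in its $Vqd$-class. Put
\[
\beta=\max_{V^*}\sum_{d\mid V^*,\ d\le Q_0}j_d\,\rho(d),
\]
the maximum being over squarefree $V^*$ coprime to $Vq$ with at most $4E$ primes from $(w,Q_0]$. By \eqref{gain} and Step 2, $h_{Vqd}\gg\lambda_1j_d2^{-\omega(d)}$.

Let $V'$ contain each prime $p\in(w,Q_0]$ not dividing $Vq$ independently with probability $E'/p$, where $E'=E/(C\log L)$. For $d\mid V^*$ with $d\le Q_0$, the event that $(V',V^*)=d$ and $\omega(V')\le2E$ has probability $\gg E'^{\omega(d)}/d$. These events are disjoint, and on them $h_{VqV'}\ge h_{Vqd}/2$. By Cauchy--Schwarz,
\[
\E\,1_{\omega(V')\le2E}\,h_{VqV'}^2\gg\lambda_1^2\sum_d(E'/16)^{\omega(d)}(j_d\rho(d))^2\ge\frac{\lambda_1^2\beta^2}{(1+16/E')^{4E}}\gtrsim\lambda_1^2\beta .
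\]
Pass to the blocks $\Delta_2$ on which $\beta$ lies in one dyadic range, and fix $V'$. With $\sigma=a/(Cj^{1/3}3^{\omega(q)}\beta)$, we obtain
\begin{equation}\label{signal}
\sigma\sum_{\theta\in\Delta_2}h_{VqV'}(\theta)^2\gtrsim\gamma_* .
\end{equation}

\emph{Step 4: Bessel's inequality.} Consider an admissible refinement of $\pi$ with ratio $J^{100}$, whose modulus involves at most $E$ new primes besides those of $VqV'$. We claim that, if $\mathcal C\subset\Delta_2$ and $\mathcal C-\xi$ is trivial, then
\begin{equation}\label{bessel}
\sigma|\mathcal C|\le\E_{t\sim\pi}|\pi_t(Fe_\xi)|^2+J^{-10}.
\end{equation}
By purity of the refinement, differences within a family of $\mathcal C$ have denominators dividing its modulus. So the Gram matrix of the blocks, in the coordinates not dividing $Vq$, has row sums $O(\beta)$. The coordinates dividing $q$ cost a factor $3^{\omega(q)}$, which bounds the density of the squares there. Those dividing $V$ cost $O(j^{1/3})$, by \eqref{gram}. Thus the Gram matrix of $\mathcal C$ on $\pi$ has norm at most $a/(4\sigma)$, if the constant in $\sigma$ is large.

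Put $\phi=\sum_{\mathcal C}\overline{\pi(Fe_\theta)}e_\theta$. Since $\phi e_{-\xi}$ is nearly constant on each $\pi_t$, \eqref{tile} gives
\[
\sum_{\theta\in\mathcal C}|\pi(Fe_\theta)|^2=\pi(F\phi)\le\big(\E_t|\pi_t(Fe_\xi)|^2\big)^{1/2}\|\phi\|_{L^2(\pi)}+J^{-50}.
\]
This proves \eqref{bessel}.

\emph{Step 5: iteration.} Let $\gamma$ be the left side of \eqref{signal}. We may assume that $\gamma\ge\gamma_0$, and apply Lemma \ref{grid}. In its first alternative, \eqref{bessel} with $\xi=0$ gives $\gamma\ll\E_t|\pi_t(F)|^2$. This is $O(\tau)$: when $F=F_0-1$, the values $\pi_t(F)$ lie in $[-1,\eta]$ by \eqref{spread}, and their mean is $\pi(F)+o(\eta)$.

In the second alternative, \eqref{bessel} with $\xi=\theta$ gives a refined cell with
\[
\sigma\sum_{\theta\in\Delta_2}|\pi_t(Fe_\theta)|^2\gg\gamma/\gamma_0 .
\]
Pigeonhole the sizes of these coefficients and form a new state on this cell. By \eqref{state}, it has $\sigma\sum h^2\gtrsim\gamma/\gamma_0$, and this exceeds $2\gamma$. Now repeat with the same $\sigma$ and $\Delta_2$. Since $\gamma\ll J^2$ always, the first alternative occurs within $L^4$ rounds. The refinements stay admissible and involve at most $L^4\log^2R\le E$ new primes. Hence $\gamma_*\lesssim\tau+\gamma_0$.
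\end{proof}

\section{Proof of Proposition \ref{key}}\label{s:key}

Let $W_0$ be the modulus of $\pi_0$. Increase the height of its norm by $T^{11}$ and purify to level $R^+$, using a multiplier $V$. Put $W=|c_1\cdots c_s|VW_0$, and use the resulting norm, with $N=X^2/W$, for each of the moduli $W/c_i$. Let $\varpi_0$ be its weight, and let $\varpi$ be the weight of $T^3$ times this norm.

Choose the centre at random from $\pi_0$. By \eqref{tile}, \eqref{spread} and Markov's inequality, we can arrange that $F_0$ has mean at least $1-\gamma_0$ on the cells $\nu_i\varpi_0^2$ for $i=1,2$ and $\nu_i\varpi$ for $i\ge3$. Put
\[
G_i=F_0\nu_i\varpi_0\quad(i=1,2),\qquad G_i=F_0\nu_i\varpi\quad(i\ge3).
\]
Then $\|G_i\|_{\nu_i}\ll T^3\|\varpi_0\|_2$ for $i=1,2$, and $\|\varpi_0\|_2^2\gg1/N$.

\subsection*{Shrinking the arcs}
Relative to the global window, all the $G_i$ are bounded by $B=\exp(2\Xi^5)$.

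In case (b), first split $\cD$ at random into two halves, as in Proposition \ref{top}. By \eqref{LV}, the contributions of the individual $d\in\cD$ to $\hat G_i$ exceed $1/P$ only on $P^C$ intervals of length $1/N$. Hoeffding's inequality on a net of these intervals provides a splitting that changes each $\hat G_i$ by at most $P^{-1/3}$ everywhere.

Start at the level of Proposition \ref{top}, and apply Proposition \ref{descent} repeatedly, each time with $z_0=\epsilon^{-C}$. The choices are as follows.
\begin{enumerate}
\item While $\log z>P$, take $\epsilon=(\log z)^{-C}$. The errors are $O(T^{-1}(\log z)^{-1}\|\varpi_0\|_2^2)$, and the values of $\log z$ decrease at least geometrically.
\item Take $\epsilon=P^{-C}$, unless the level is already $P^{O(1)}$. Then take $\epsilon=\exp(-\Xi^6)$. The level is now $\exp(O(\Xi^6))<P$, and Lemma \ref{move1} lets us undo the splitting of $\cD$.
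\item Use the window $\varpi$, with $B=T^3$ and $\epsilon=T^{-C}$.
\end{enumerate}
These levels are fixed in advance. We may therefore choose each set of arcs around the frequencies needed in the next step as well. Before the last step, we include a $1/N$-net of $\Theta_\epsilon+\Sigma_T$. This has size $\exp(O(\Xi^5))$, and makes the global arcs into arcs for the window $\varpi$.

We end with $z=T^{O(1)}$ and arcs $\M$ around $0$, covered by $J$ translates of the set $\Sigma_T$ belonging to $\varpi$, such that
\begin{equation}\label{zero}
I(\M,z)=o(\|\varpi_0\|_2^2).
\end{equation}

\subsection*{Evaluating the integral}
If every $F_0$ is replaced by $1$, then Lemma \ref{move2} and \eqref{cellF} give
\[
I(\M,z)=\int\hat\varpi_0^2\hat\varpi^{s-2}+o(\|\varpi_0\|_2^2)=(1+o(1))\|\varpi_0\|_2^2 .
\]
We claim that, for $i\le2<i'$ and $F,F'\in\{1,F_0,F_0-1\}$,
\begin{equation}\label{pair}
\int_\M|\widehat{F\nu_i\varpi_0}|^2\,|\widehat{F'\nu_{i'}\varpi}|^2\lesssim\|\varpi_0\|_2^2,
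\end{equation}
with an extra factor $\gamma_0$ if $F$ or $F'$ is $F_0-1$. Granting this, replace the $F_0$ by $1$ one at a time. Cauchy--Schwarz and $\Sg_z\gtrsim1$ bound the total change by $\lesssim\gamma_0^{1/2}\|\varpi_0\|_2^2$. This contradicts \eqref{zero}.

To prove \eqref{pair}, distribute the integral as mass among the base points of the $J$ translates. Discard those carrying less than $J^{-2}$ of the total. Put $J_1=J^{100}$ and
\[
B(\zeta,j)=\zeta+\{r:\den r\le J_1^j\}+\Sigma_{TJ_1^j}.
\]
Choose a remaining base point $\zeta$, and the least $j$ for which $B(\zeta,j+1)$ has at most twice the remaining mass of $B(\zeta,j)$. Keep the points in the smaller ball, delete those in the larger, and repeat. Always $j\ll\log J$. Retain only the balls with the most popular radius $j$, and move each retained point to its associated $\zeta+r$. Call the resulting set $\Delta$.

Multiply the norm by $J_1^{j+1/2}$, and let $\varpi'$ be the new weight. By \eqref{cellF}, $\Delta$ is clean for the new norm, its families being the balls subdivided into cosets of $\mathcal Q$. A proportion $\gtrsim1$ of the integral comes from points $\alpha\in\theta+\Sigma_{2TJ_1^j}$ with $\theta\in\Delta$.

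Write $\pi_t,\pi'_{t'}$ for the cells of $\nu_i,\nu_{i'}$ with weight $\varpi'$. For these $\alpha$, \eqref{tile} gives
\[
|\widehat{F'\nu_{i'}\varpi}(\alpha)|^2\ll\E_{t'\sim\varpi}|\pi'_{t'}(F'e_\theta)|^2+J^{-10}.
\]
Also $\hat\varpi'(\alpha-\theta)\ge1/2$ there. By Parseval, the integral of $|\widehat{F\nu_i\varpi_0}|^2$ over this neighbourhood of $\theta$ is
\[
\ll\sum_t\varpi_0(t)^2\big(|\pi_t(Fe_\theta)|^2+J^{-10}\big).
\]
Apply Proposition \ref{spec} for each $t,t'$, exchanging the roles of the two cells if $F'=F_0-1$. By \eqref{tile} and our choice of centre, the mean of $\tau$ is $O(\gamma_0)$ when the relevant function is $F_0-1$. This proves \eqref{pair}, and with it Proposition \ref{key}. \qed

\section{Proof of Theorem \ref{main}}\label{s:end}

\subsection*{The upper bounds}
It suffices to consider a free set $A\subset(X/2,X]$. Every set $\{y:ty\in A\}$ is also free. Write $\varepsilon(X)=\exp(-(\log X)^c)$, where $c$ may decrease from line to line.

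We first show that all but $O(X\varepsilon(X))$ elements of $A$ have a prime factor $p>X^{1/2}$ with $\chi(p)=-1$. Put $Z=\exp((\log X)^{1/4})$, and write $x=ty$ with $t$ $Z$-smooth and $y$ $Z$-rough. By Rankin's trick we may assume that $t\le X^{1/3}$. If $\chi(y)=1$, apply Proposition \ref{key}(a) for each $t$. If $\chi(y)=-1$ and $y$ is composite, write $y=py'$ with $\chi(p)=-1$. Then $y'>Z$ is $Z$-rough and $\chi(y')=1$, so Proposition \ref{key}(a) applies for each $tp$. These cases contribute $O(X\varepsilon(Z)\log X)$, which is acceptable. In the remaining case $y$ is the required prime. This proves part (ii), where no such prime exists.

For part (i), apply the same statement to $\{t:tp\in A\}$ for each such $p$. By Chebyshev's estimate, the exceptional elements number
\[
\ll\sum_{X^{1/2}<p\le X}\frac Xp\,\varepsilon(X/p)\ll\frac X{\log X}.
\]
Every other element is $t'p'p$, with $t'<p'<X^{1/2}$ and $\chi(p')=\chi(p)=-1$. Fix $t'$ and a dyadic range $p'\in(P,2P]$. The number of such elements is
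\[
\ll\varepsilon(P)\frac X{t'\log X}.
\]
This is trivial for bounded $P$. It follows from Proposition \ref{key}(b) when $P\le\exp((\log X)^c)$, and from Proposition \ref{key}(a), with a smaller $\vartheta$, for larger $P$. Summing over $t'\le2P$ and dyadic $P$ gives $O(X/\log X)$.

\subsection*{The lower bound}
Let $d_0$ be a non-square, and choose $b$ coprime to $C_0$ with $\chi(b)=-1$. Let $A$ be the set of primes $p\equiv b\pmod{C_0}$ in $[(1-c)X,X]$, so that $|A|\gg X/\log X$.

Take a solution in $A$. In the coordinates \eqref{herm}, the numbers $n,\ell,m_1,m_2$ are integers, $n$ is positive and coprime to $C_0$, and $n\equiv b\pmod{4d_0}$. Hence some prime $p$ with $\chi(p)=-1$ divides $n$ to an odd power. The right side of \eqref{herm} is then divisible by $p$, so $p$ divides $m_1$ and $m_2$. That side is zero or has even $p$-adic valuation, so $p$ also divides $\ell$. Thus $p$ divides every $x_i$. As the $x_i$ are prime, they are all equal, and $A$ is free. This completes the proof of Theorem \ref{main}. \qed

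\medskip
For Corollary \ref{rado}, let $K$ be the union of the subspaces $y_i=y_j$. Apply Proposition \ref{key}(a) to the largest colour class among the primes in $(X/2,X]$ with $\chi(p)=1$.

\end{document}
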